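\documentclass[12pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks

\title{Character rigidity for irreducible lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\X}{{\mathbb X}}
\newcommand{\G}{{\mathbf G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ttr}{{\rm (T_{tr})}}

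\begin{document}

\begin{abstract}
We prove Connes' conjecture that every irreducible lattice in a semisimple group of rank at least two is character rigid. The local fields are arbitrary, and the main new case is that of cocompact lattices in products of groups of rank one. The key step is that these lattices satisfy Kazhdan's property (T) for representations into finite von Neumann algebras. Operator-algebraic superrigidity, essential freeness of measure-preserving actions, and property $(\tau)$ for all subgroups of finite index follow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The trace of a unitary representation of a finite group is positive definite and constant on conjugacy classes. Both conditions make sense on any group, but the supply of such functions depends heavily on the topology. Segal and von Neumann \cite{segneu} found that a connected semisimple Lie group without compact factors has no continuous ones besides the constants. A discrete group always has some, and Thoma \cite{thoma} showed that they correspond to its representations into finite von Neumann algebras. In this note we use the theorem of Segal and von Neumann for a semisimple group to classify these functions on its lattices. We first fix the terminology.

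\begin{defn}
A \emph{character} on a countable group $\Gamma$ is a positive definite class function $\varphi\colon\Gamma\to\C$ with $\varphi(e)=1$. It is called
\begin{itemize}
\item \emph{extremal}, if it is an extreme point of the convex set of characters,
\item \emph{finite-dimensional}, if it is the normalized trace of a finite-dimensional unitary representation, and
\item \emph{induced from} a normal subgroup, if it vanishes outside that subgroup.
\end{itemize}
The group $\Gamma$ is \emph{character rigid} if each of its extremal characters is finite-dimensional or induced from the center.
\end{defn}

The indicator function of a normal subgroup is a character. So is the measure of the fixed point set in a probability measure-preserving action. For this reason, character rigidity of a lattice strengthens both the normal subgroup theorem of Margulis \cite{margulis} and the theorem of Stuck and Zimmer \cite{stuckzimmer} on stabilizers. If the center is trivial, it says that the regular representation is the only one which generates a II$_1$-factor. Connes conjectured that every irreducible lattice in a semisimple group of higher rank is character rigid, see \cite{jones} and \cite[Problem 4.2]{houdayer}.

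The first lattices for which this was verified are the groups $SL_n(\Z)$ with $n\geq3$, in the work of Bekka \cite{bekka}. Peterson and Thom \cite{pt} treated $SL_2(R)$, where $R$ is an infinite field or a localization of an order in a number field with infinitely many units. Their rings give the first examples in which no factor of the ambient group has property (T). The result for fields was extended to isotropic simple groups by Bekka \cite{bekkafields}, and elementary groups over Noetherian rings were studied by Lavi and Levit \cite{lavilevit}.

A second line of work uses boundary theory. It begins with Creutz--Peterson \cite{creutzpeterson}, Peterson \cite{peterson} and Boutonnet--Houdayer \cite{bh}, and leads to the following theorem of Bader, Boutonnet, Houdayer and Peterson \cite{bbhp,bbh}: an extremal character on a higher rank arithmetic group is either induced from the center or generates an amenable factor. This proves the conjecture whenever some non-compact factor has property (T). More recently, Dogon, Glasner, Gorfine, Hanany and Levit \cite{dgghl} extended the method of Peterson and Thom to all non-uniform lattices in characteristic different from two. That method needs unipotent elements, and so it does not reach cocompact lattices in products of groups of rank one, such as $SL_2(\R)\times SL_2(\R)$. For these, Dogon and Vigdorovich \cite{dv} related the conjecture to Hilbert--Schmidt stability. Machado and Yifrach \cite{my} proved the Stuck--Zimmer conjecture for all irreducible lattices in real Lie groups of higher rank, which concerns the characters coming from actions.

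\vspace{0.2cm}

Our first aim is to prove the conjecture in full. We show that \emph{every irreducible lattice in a product of isotropic almost simple groups over local fields, of total rank at least two, is character rigid} (Theorem \ref{lattices}). Nothing is assumed about the characteristic, cocompactness or property (T). The same holds for $S$-arithmetic subgroups of simply connected groups, where the set of places $S$ may be infinite (Theorem \ref{arithmetic}).

Our second aim is the spectral gap statement behind these theorems. If a representation of one of these groups into a finite von Neumann algebra $N$ has almost invariant vectors in $L^2(N)$, then it has an invariant vector. This excludes the hyperfinite II$_1$-factor, which is the only possibility left by \cite{bbhp,bbh}. It also gives property $(\tau)$ with respect to \emph{all} subgroups of finite index, without any use of the congruence subgroup property.

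The idea is as follows. Let $\Gamma$ be a lattice in $G_1\times G_2$, and let $\xi$ be an almost $G_2$-invariant section of the flat $N$-bundle over $X=(G_1\times G_2)/\Gamma$. For $h\in G_1$, the product $\xi^*\cdot h\xi$ is an ordinary $N$-valued function on $X$. It is again almost $G_2$-invariant, however large $h$ is. The theorem of Segal and von Neumann makes its mean small for suitable $h$, and this contradicts the spectral gap of $G_2$ on $L^2_0(X)$. In this way a gap for the trivial bundle, which is known for congruence lattices by Clozel's theorem \cite{clozel}, spreads to all bundles. The argument is a twisted relative of the tensor product principle of Burger and Sarnak \cite{burgersarnak}. Averaging almost invariant vectors along the commuting factor is also central to \cite{my}. There it is combined with local spectral gap for stabilizers, which we do not use.

\vspace{0.2cm}

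Section \ref{rigidity} contains the main proposition and the two rigidity theorems. In Section \ref{functionfields} we prove the analogue of Clozel's theorem over function fields in the generality that we need. Section \ref{oas} deals with measure-preserving actions and with superrigidity, and Section \ref{other} with finite-dimensional representations.

\section{Character rigidity}\label{rigidity}

\subsection{Generalities}

Discrete groups are countable, locally compact groups are second countable, and von Neumann algebras have separable predual. A unitary representation $\rho$ of a locally compact group has \emph{spectral gap} if it does not have almost invariant vectors. This is equivalent to $\|\rho(\mu)\|<1$ for some symmetric probability measure $\mu$, see \cite[Appendix G]{bhv}. We call $\rho$ \emph{weakly mixing} if it has no non-zero finite-dimensional subrepresentation. Weak mixing passes to subgroups of finite index and to tensor products with arbitrary representations.

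Let $N$ be a von Neumann algebra with a faithful normal tracial state $\tau$. A homomorphism $\pi\colon\Gamma\to U(N)$ is called a \emph{tracial representation}, and we let it act on $L^2(N)$ by left multiplication. Replacing $N$ by $\pi(\Gamma)''$ only changes multiplicities. Finite-dimensional unitary representations are tracial, up to multiplicity.

By the GNS-construction, each character has the form $\varphi=\tau\circ\pi$ for a tracial representation which generates an algebra $L(\Gamma,\varphi)$. The central decomposition of this algebra is the unique decomposition of $\varphi$ into extremal characters \cite{thoma}. An extremal character is either finite-dimensional or generates a II$_1$-factor. We call $\varphi$ weakly mixing if $\pi$ is. This means that the decomposition of $\varphi$ has no atom at a finite-dimensional character.

We say that a locally compact group has the \emph{Segal--von Neumann property} if every continuous homomorphism from it to a group $(U(N),\|\cdot\|_2)$ is trivial. The following form of the theorem in \cite{segneu} is well known.

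\begin{lem}\label{svn}
Let $\G$ be a simply connected, almost simple and isotropic group over a local field $k$. Then $\G(k)$ has the Segal--von Neumann property, and so does every restricted product of such groups.
\end{lem}
\begin{proof}
The group $\G(k)$ is generated by the unipotent radicals of its parabolic subgroups \cite[Theorem I.2.3.1]{margulis}. If $u$ lies in such a radical, then $a^nua^{-n}\to e$ for some $a\in\G(k)$. For a continuous homomorphism $\pi$ we get $\|\pi(u)-1\|_2=\|\pi(a^nua^{-n})-1\|_2\to0$, so $\pi(u)=1$. A restricted product is topologically generated by its factors.
\end{proof}

The next property lies between Kazhdan's property (T) and property (T;FD) of Lubotzky and Zimmer \cite{lz}. Related notions are studied in \cite{dv}.

\begin{defn}
A group $\Gamma$ has \emph{property $\Ttr$} if every tracial representation of $\Gamma$ without non-zero invariant vectors has spectral gap.
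\end{defn}

\begin{lem}\label{permanence}
Property $\Ttr$ passes to quotients, to extensions, and to subgroups and overgroups of finite index.
\end{lem}
\begin{proof}
The claim on quotients is clear. Let $\Gamma'\lhd\Gamma$ be such that $\Gamma'$ and $\Gamma/\Gamma'$ have the property, and let $\pi$ be a tracial representation of $\Gamma$ without invariant vectors. We may assume $N=\pi(\Gamma)''$. The projection $p$ onto the $\Gamma'$-invariant vectors is then central in $N$. The part $\pi p^\perp$ has spectral gap already on $\Gamma'$, and $\pi p$ has spectral gap as a representation of $\Gamma/\Gamma'$. This proves the claim on extensions.

If $\Gamma'$ has index $n$ in $\Gamma$ and $\pi\colon\Gamma'\to U(N)$ is tracial, then the induced representation takes values in $U(M_n(N))$. It has invariant vectors only if $\pi$ does, and it has almost invariant vectors if $\pi$ does. So the property passes from $\Gamma$ to $\Gamma'$. For overgroups, pass to the normal core and note that finite groups have property $\Ttr$.
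\end{proof}

\begin{lem}\label{consequences}
Suppose that $\Gamma$ has property $\Ttr$.
\begin{enumerate}
\item There are a finite set $Q\subset\Gamma$ and $\varepsilon>0$ such that $\max_{g\in Q}\|\pi(g)\xi-\xi\|\geq\varepsilon\|\xi\|$ for every tracial representation $\pi$ without invariant vectors and every vector $\xi$.
\item In each finite dimension, $\Gamma$ has only finitely many irreducible unitary representations up to equivalence.
\item An extremal character $\varphi$ with $L(\Gamma,\varphi)$ amenable is finite-dimensional.
\item If $\Gamma$ is character rigid, then every weakly mixing character is induced from the center.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise, take a sequence of counterexamples $\pi_n\colon\Gamma\to U(N_n)$ with $Q_n\nearrow\Gamma$ and $\varepsilon_n\to0$. Their direct sum is tracial for $\sum_n2^{-n}\tau_n$. It has almost invariant vectors but no invariant ones.

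(2) Let $\pi,\pi'\colon\Gamma\to U(d)$ be irreducible and inequivalent. Apply (1) to $\pi\otimes\overline{\pi'}$ and the identity matrix. This gives $\max_{g\in Q}\|\pi(g)-\pi'(g)\|\geq\varepsilon$, and $U(d)^Q$ is compact.

(3) Put $M=L(\Gamma,\varphi)$. By amenability, the conjugation action of $\Gamma$ on the Hilbert--Schmidt operators of $L^2(M)$ has almost invariant vectors, see \cite{connes} or \cite[Theorem 5.1]{bekkaamen}. This action is the tracial representation $\pi\otimes\bar\pi\colon\Gamma\to U(M\bar\otimes M^{\rm op})$. Hence some non-zero Hilbert--Schmidt operator commutes with $\pi(\Gamma)$. Thus $\pi$ has a finite-dimensional subrepresentation, and the factor $M$ is finite-dimensional.

(4) By (2), the finite-dimensional extremal characters form a countable set. This set therefore has measure zero in the decomposition of a weakly mixing character.
\end{proof}

\subsection{The main proposition}

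Let $G=G_1\times G_2$ be a product of locally compact groups and let $\Gamma\subset G$ be a lattice. We give $X=G/\Gamma$ its invariant probability measure and denote by $\rho_0$ the representation of $G$ on $L^2_0(X)=L^2(X)\ominus\C$.

For a tracial representation $\pi\colon\Gamma\to U(N)$, let $\KK$ be the Hilbert space of measurable maps $\xi\colon G\to L^2(N)$ with
$$\xi(g\gamma)=\pi(\gamma)^*\xi(g)\quad(g\in G,\ \gamma\in\Gamma),\qquad \|\xi\|^2=\int_X\|\xi(g)\|_2^2<\infty .$$
The induced representation $\rho_\pi$ acts on $\KK$ by left translation, and we abbreviate $\rho_\pi(s)\xi$ to $s\xi$. It commutes with the right action of $N$. We call $\xi$ \emph{bounded} if it takes values in $N$ and the essential supremum $\|\xi\|_\infty$ of the operator norms is finite. A Borel section of $G\to X$ identifies $\KK$ with $L^2(X)\otimes L^2(N)$ as a right $N$-module. In particular, the bounded vectors are dense.

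\begin{prop}\label{main}
Suppose that $G_1$ and $G_2$ have the Segal--von Neumann property and that $\Gamma$ projects densely to $G_2$. Let $\pi$ be a tracial representation of $\Gamma$ without non-zero invariant vectors. Then
$$\|\rho_\pi(\mu)\|^2\leq\|\rho_0(\mu)\|$$
for every symmetric probability measure $\mu$ on $G_2$. In particular, if $\rho_0|_{G_2}$ has spectral gap, then $\Gamma$ has property $\Ttr$.
\end{prop}
\begin{proof}
\emph{Step 1: there is no non-zero $G_1$-invariant vector in $\KK$.} We use the familiar extension argument for continuous vectors, compare \cite{margulis,creutzpeterson}. Write $\gamma_2$ for the image of $\gamma\in\Gamma$ in $G_2$. Let $\mathcal L$ be the set of $\eta\in L^2(N)$ such that $\pi(\gamma^{(n)})\eta\to\eta$ whenever $\gamma^{(n)}_2\to e$. This is a closed subspace, invariant under $\pi(\Gamma)$ and under the right action of $N$. So $\mathcal L=pL^2(N)$ for a projection $p\in N$ commuting with $\pi(\Gamma)$.

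Suppose $p\neq0$. Since $p\in\mathcal L$, the homomorphism $\gamma\mapsto\pi(\gamma)p$ to $U(pNp)$ is continuous for the topology pulled back from $G_2$. The $2$-norm defines a complete bi-invariant metric on $U(pNp)$, so this homomorphism extends continuously to $G_2$. The extension is trivial, and $p$ is an invariant vector for $\pi$. This contradiction shows that $\mathcal L=0$.

Now let $\xi\neq0$ be $G_1$-invariant. After convolving with a suitable function in $C_c(G)$ and translating, we may assume that $\xi$ is continuous and $\xi(e)\neq0$. Then $\pi(\gamma)\xi(e)=\xi(\gamma^{-1})=\xi(\gamma_2^{-1})$. Hence $\xi(e)\in\mathcal L$, which is impossible.

\smallskip
For the rest of the proof fix a bounded vector $\xi\in\KK$ with $\|\xi\|_\infty\leq1$. For $h\in G_1$ put
$$f_h(g)=\xi(g)^*\,(h\xi)(g).$$
This function is right $\Gamma$-invariant, so $f_h\in L^2(X,L^2(N))$, and $\|f_h\|\leq1$.

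\smallskip
\emph{Step 2: for every $\varepsilon>0$ there are $h_1,\dots,h_m\in G_1$ and $t_1,\dots,t_m\geq0$ with $\sum_it_i=1$ such that}
\begin{equation}\label{smallmean}
\sum_{i,j}t_it_j\Big\|\int_Xf_{h_j^{-1}h_i}\Big\|_2^2\leq\varepsilon .
\end{equation}
Let $\BB\cong B(L^2(X))\bar\otimes N$ be the commutant of the right action of $N$ on $\KK$, with its semifinite trace $\Tr$. It contains $\rho_\pi(G)$, so $G_1$ acts unitarily on $L^2(\BB,\Tr)$ by conjugation.

This action has no non-zero invariant vector. Indeed, a spectral projection of the absolute value of such a vector would be a non-zero projection $q\in\BB$ of finite trace commuting with $\rho_\pi(G_1)$. Then $h\mapsto\rho_\pi(h)q$ is a continuous homomorphism from $G_1$ to the unitary group of the finite von Neumann algebra $q\BB q$. It must be trivial, and this contradicts Step 1.

A bounded vector $\eta$ defines a right $N$-linear bounded operator $L_\eta\colon L^2(N)\to\KK$ by $L_\eta(x)=\eta x$. We have
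$$L_\eta^*L_{\eta'}=\int_X\eta^*\eta'\in N,\qquad \Tr(L_{\eta'}xL_\eta^*)=\tau(xL_\eta^*L_{\eta'})\quad(x\in N).$$
So $T=L_\xi L_\xi^*$ lies in $L^2(\BB,\Tr)$. Its conjugate by $h\in G_1$ is $h\cdot T=L_{h\xi}L_{h\xi}^*$, and
$$\langle h\cdot T,T\rangle=\tau(L_{h\xi}^*L_\xi L_\xi^*L_{h\xi})=\Big\|\int_Xf_h\Big\|_2^2 .$$
The element of minimal norm in the closed convex hull of $G_1\cdot T$ is invariant, hence zero. We can therefore find a convex combination with $\|\sum_it_i\,h_i\cdot T\|^2\leq\varepsilon$. Expanding the square gives \eqref{smallmean}.

\smallskip
\emph{Step 3: for every such convex combination and every $s\in G_2$,}
\begin{equation}\label{lower}
|\langle s\xi,\xi\rangle|^2\leq\sum_{i,j}t_it_j\,\big\langle sf_{h_j^{-1}h_i},f_{h_j^{-1}h_i}\big\rangle .
\end{equation}
Let $\mathcal A$ be the Hilbert space of maps $a\colon G\to L^2(N)$ which satisfy $a(g\gamma)=\pi(\gamma)^*a(g)\pi(\gamma)$ and are square integrable over $X$. The group $G$ acts on $\mathcal A$ by left translation, and the constant map $1$ is an invariant unit vector. Multiplying in the opposite order, we obtain
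$$a_s=(s\xi)\,\xi^*\in\mathcal A,\qquad \langle a_s,1\rangle=\langle s\xi,\xi\rangle .$$
Since $s$ commutes with $h\in G_1$ and $\tau$ is a trace,
\begin{equation}\label{crossing}
\begin{aligned}
\langle sf_h,f_h\rangle&=\int_X\tau\big((h\xi)^*\,\xi\,(s\xi)^*\,(sh\xi)\big)\\
&=\int_X\tau\big(\xi\,(s\xi)^*\,(hs\xi)\,(h\xi)^*\big)=\langle ha_s,a_s\rangle .
\end{aligned}
\end{equation}
Hence the right side of \eqref{lower} equals $\|\sum_it_i\,h_ia_s\|^2$. This is at least $|\langle\sum_it_i\,h_ia_s,1\rangle|^2=|\langle s\xi,\xi\rangle|^2$.

\smallskip
\emph{Step 4: conclusion.} Put $r=\|\rho_0(\mu)\|$. As a representation of $G$, the space $L^2(X,L^2(N))$ is the sum of the constant functions and a multiple of $\rho_0$. So for $h\in G_1$ and $n\geq1$,
$$\int_{G_2}\langle sf_h,f_h\rangle\,d\mu^{*n}(s)\leq\Big\|\int_Xf_h\Big\|_2^2+r^n .$$
We integrate \eqref{lower} against $\mu^{*n}$ and use \eqref{smallmean} to get
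$$|\langle\rho_\pi(\mu)^n\xi,\xi\rangle|^2\leq\int_{G_2}|\langle s\xi,\xi\rangle|^2\,d\mu^{*n}(s)\leq\varepsilon+r^n .$$
Since $\varepsilon$ was arbitrary, $|\langle\rho_\pi(\mu)^n\xi,\xi\rangle|\leq r^{n/2}$ for all $n$. The spectral measure of $\xi$ for the self-adjoint operator $\rho_\pi(\mu)$ is thus supported in $[-\sqrt r,\sqrt r\,]$. The vectors $\xi$ under consideration span a dense subspace, so $\|\rho_\pi(\mu)\|\leq\sqrt r$.

For the last assertion, choose $\mu$ with $r<1$. If $\pi$ had almost invariant vectors, then so would $\rho_\pi$, because $\Gamma$ is a lattice and induction is continuous \cite[Theorem F.3.5]{bhv}. This would force $\|\rho_\pi(\mu)\|=1$.
\end{proof}

\subsection{The case of $S$-arithmetic groups}\label{arith}

Let $F$ be a global field with ring of adeles $\A$, and let $\G\subset GL_n$ be a simply connected, absolutely almost simple $F$-group. Let $S$ be a set of places, finite or infinite, which contains the archimedean ones. We write $\OO_S$ for the ring of elements of $F$ that are integral at all places outside $S$. A subgroup of $\G(F)$ is \emph{$S$-arithmetic} if it is commensurable with $\G(\OO_S)$.

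\begin{thm}\label{arithmetic}
Suppose that $\sum_{v\in S}\rk_{F_v}\G\geq2$. Then every $S$-arithmetic subgroup of $\G(F)$ has property $\Ttr$ and is character rigid.
\end{thm}

The proof combines Proposition \ref{main} with two further results. The first is part of \cite[Theorem B]{bbh}, which rests on \cite[Theorem A]{bbhp} when there are several isotropic places. In these references the letter $S$ denotes the complementary set of places.

\begin{thm}[Bader--Boutonnet--Houdayer--Peterson]\label{charmenable}
Let $\Gamma$ be as in Theorem \ref{arithmetic} and let $\varphi$ be an extremal character on $\Gamma$. Then $\varphi$ is induced from the amenable radical of $\Gamma$, or $L(\Gamma,\varphi)$ is amenable.
\end{thm}

The second concerns the space $\X=\G(\A)/\G(F)$, which carries an invariant probability measure. Recall the strong approximation theorem: if $\G$ is isotropic over $F_v$, then $\G(F_v)\G(F)$ is dense in $\G(\A)$, see \cite{prasad} and \cite[II.6.8]{margulis}. In particular, $\G(F_v)$ acts ergodically on $\X$.

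\begin{thm}\label{tau}
If $\G$ is isotropic over $F_v$, then the representation of $\G(F_v)$ on $L^2_0(\X)$ has spectral gap.
\end{thm}

For number fields this is Clozel's theorem \cite{clozel}, of which there is a second proof in \cite{emmv}. Function fields were treated by Mohammadi and Tamam \cite{mt}, who work with groups that have no non-standard isogenies. Section \ref{functionfields} gives a proof for all groups over function fields.

\begin{proof}[Proof of Theorem \ref{arithmetic}]
Let $S_0\subset S$ be the set of places at which $\G$ is isotropic. The set $S\setminus S_0$ is finite. Put
$$G={\prod_{v\in S_0}}'\G(F_v),\qquad K=\prod_{v\in S\setminus S_0}\G(F_v)\times\prod_{v\notin S}\G(\OO_v).$$
The group $K$ is compact, $G\times K$ is open in $\G(\A)$, and $\Gamma_0=\G(\OO_S)$ equals $\G(F)\cap(G\times K)$. By strong approximation, $\Gamma_0$ is a lattice in $G$ with $G/\Gamma_0=K\backslash\X$.

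If $S_0$ consists of a single place, then $G$ is almost simple of rank at least two, and $\Gamma_0$ has property (T) \cite[Chapter 1]{bhv}. Otherwise, fix $v\in S_0$ and write $G=G_1\times G_2$ with $G_2=\G(F_v)$. Both factors have the Segal--von Neumann property by Lemma \ref{svn}. Strong approximation at another place of $S_0$ shows that $\Gamma_0$ projects densely to $G_2$. By Theorem \ref{tau}, $G_2$ has spectral gap on $L^2_0(G/\Gamma_0)\subset L^2_0(\X)$. So Proposition \ref{main} applies. In both cases $\Gamma_0$ has property $\Ttr$, and by Lemma \ref{permanence} so does every $S$-arithmetic group $\Gamma$.

The group $\Gamma$ is not amenable, since it is commensurable with a lattice in $G$. Its normal subgroups are central or of finite index \cite[Theorem VIII.2.6]{margulis}. Hence its amenable radical is its center, which is finite. Character rigidity now follows from Theorem \ref{charmenable} and Lemma \ref{consequences}(3).
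\end{proof}

\begin{rem}
Let $R$ be a localization of an order in a number field. Then $SL_2(R)$ is $S$-arithmetic for some $S$, and $|S|\geq2$ exactly when $R$ has infinitely many units. These are the rings in \cite{pt}, where it is also shown that the finite-dimensional characters factor through finite quotients. That addition is false in general. For instance, the Hamilton quaternions of norm one with coefficients in $\Z[\frac1{15}]$ form a cocompact lattice in $SL_2(\Q_3)\times SL_2(\Q_5)$. Theorem \ref{arithmetic} applies to this group, and it is dense in $SU(2)$.
\end{rem}

\subsection{Characters on irreducible lattices}

We now come to the conjecture itself. Irreducibility is meant in the usual sense of \cite{margulis}: the lattice does not virtually split along a non-trivial product decomposition of the ambient group.

\begin{thm}\label{lattices}
Let $H$ be one of the following groups.
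\begin{enumerate}
\item A product $\prod_{i=1}^n\mathbf H_i(k_i)$ with $\sum_i\rk_{k_i}\mathbf H_i\geq2$, where each $k_i$ is a local field and $\mathbf H_i$ is a connected, almost $k_i$-simple, isotropic $k_i$-group.
\item A connected semisimple real Lie group without compact factors, of real rank at least two and with arbitrary center.
\end{enumerate}
Then every irreducible lattice $\Gamma\subset H$ is character rigid. If the center of $H$ is finite, as it always is in case {\rm(1)}, then $\Gamma$ also has property $\Ttr$.
\end{thm}
\begin{proof}
Let $C$ be the intersection of $\Gamma$ with the center of $H$. Then $\bar\Gamma=\Gamma/C$ is an irreducible lattice in the corresponding product of adjoint groups (for case (2), see \cite[Corollary 5.17]{ragbook}). By the Borel density theorem, all non-trivial conjugacy classes of $\bar\Gamma$ are infinite.

We apply the arithmeticity theorem of Margulis and Venkataramana, see \cite[Theorem IX.1.11]{margulis} and \cite{venky}. The finite generation that it requires in positive characteristic is supplied by \cite{rag}. After passing to the simply connected cover, it yields a group $\Lambda$ as in Theorem \ref{arithmetic} and a homomorphism $\theta\colon\Lambda\to\bar\Gamma$ whose image has finite index. Central elements of $\Lambda$ are sent to elements with finite conjugacy class, so they lie in the kernel of $\theta$. If $C$ is finite, then Lemma \ref{permanence} shows that $\Gamma$ has property $\Ttr$.

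Let $\varphi$ be an extremal character on $\Gamma$ which is not finite-dimensional. Its GNS-representation $\pi$ generates a II$_1$-factor. So $\pi$ is weakly mixing and $\pi(C)$ consists of scalars. Hence $\psi=|\varphi|^2$ is a character on $\bar\Gamma$. It is weakly mixing, being a matrix coefficient of $\pi\otimes\bar\pi$. Then $\psi\circ\theta$ is weakly mixing too. By Theorem \ref{arithmetic} and Lemma \ref{consequences}(4), $\psi$ vanishes on $\theta(\Lambda)\setminus\{e\}$.

Let $g\in\bar\Gamma\setminus\{e\}$. Infinitely many distinct conjugates $g_1,g_2,\dots$ of $g$ lie in one left coset of $\theta(\Lambda)$, and then $\psi(g_j^{-1}g_i)=0$ for $i\neq j$. In the GNS-space of $\psi$ these elements give an orthonormal sequence. Each member has inner product $\psi(g)$ with the cyclic vector, so $\psi(g)=0$ by Bessel's inequality. Thus $\varphi$ is induced from $C$.
\end{proof}

\begin{rem}
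Proposition \ref{main} also makes sense for non-linear lattices, such as those in products of automorphism groups of trees. We do not know whether $\rho_0|_{G_2}$ always has spectral gap in that setting, and we claim no unconditional result there.
\end{rem}

\section{Spectral gap over function fields}\label{functionfields}

In this section we prove Theorem \ref{tau} for a global function field $F$. For a place $u$, let $\G(\A^u)$ be the subgroup of $\G(\A)$ with trivial component at $u$. By ergodicity and the Howe--Moore theorem \cite{howemoore}, an unbounded subgroup of $\G(F_u)$ fixes no non-zero vector in $L^2_0(\X)$. We distinguish three cases.

\subsection{Groups of type $A_1$}\label{aone}

Here $\G=SL_1(D)$ for a quaternion algebra $D$, possibly split, and $\G(F_v)=SL_2(F_v)$. Cuspidal automorphic representations of $GL_2$ over $F$ with unitary central character are tempered at every place, by Drinfeld \cite{drinfeld}; see also \cite[Th\'eor\`eme VI.10]{lafforgue}. The continuous spectrum is tempered and the residual spectrum consists of one-dimensional representations.

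Together with the Jacquet--Langlands correspondence \cite{jl}, this shows that $SL_2(F_v)$ acts by a tempered representation on the orthogonal complement in $L^2(D_\A^\times/D^\times)$ of the functions that factor through the reduced norm. The fibers of the reduced norm are the translates of $\X$. So this complement is a direct integral of copies of $L^2_0(\X)$, each twisted by conjugation with an element of $GL_2(F_v)$. It follows that $L^2_0(\X)$ is tempered, and in particular it has spectral gap.

\subsection{Isotropic groups}

If $\G$ is isotropic over $F$, then there is an $F$-homomorphism $\iota\colon SL_2\to\G$ with finite kernel \cite[Th\'eor\`eme 7.2]{boreltits}. It induces a map from $\X_0=SL_2(\A)/SL_2(F)$ to $\X$, again denoted by $\iota$. The next lemma is the restriction principle of Burger and Sarnak \cite{burgersarnak} in our setting.

\begin{lem}\label{restriction}
As a representation of $SL_2(F_v)$, the space $L^2(\X)$ is weakly contained in $L^2(\X_0)$.
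\end{lem}
\begin{proof}
Let $f$ be locally constant with compact support on $\X$, and let $Q\subset SL_2(F_v)$ be compact. The functions $\phi_s=(\iota(s)f)\bar f$ with $s\in Q$ are all fixed by one compact open subgroup $K=K_v\times K^v$ of $\G(F_v)\times\G(\A^v)$. Let $\nu$ be the image in $\X$ of the invariant probability measure on $\X_0$, and let $m_K$ be the Haar probability measure of $K$.

As $K$ is open, $m_K*\nu$ is absolutely continuous. The group $\G(\A^v)$ acts ergodically on $\X$. So for $\varepsilon>0$ there is a finitely supported probability measure $\beta$ on $\G(\A^v)$ such that the density of $\beta*m_K*\nu$ is $\varepsilon$-close to $1$ in $L^1(\X)$. For $s\in Q$, the number $\langle\iota(s)f,f\rangle=\int_\X\phi_s$ then differs by at most $\varepsilon\|f\|_\infty^2$ from
\begin{align*}
\int\phi_s\,d(\beta*m_K*\nu)&=\int\phi_s\,d(\beta*m_{K^v}*\nu)\\
&=\int\langle sf_c,f_c\rangle\,d(\beta*m_{K^v})(c).
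\end{align*}
Here $f_c\in L^2(\X_0)$ is given by $f_c(y)=f(c\,\iota(y))$, and we used that $\G(F_v)$ commutes with $\G(\A^v)$.
\end{proof}

Let $\mu$ be a symmetric, absolutely continuous probability measure of full support on $SL_2(F_v)$. By Section \ref{aone}, its spectrum on $L^2(\X_0)$ lies in $[-r,r]\cup\{1\}$ for some $r<1$. By Lemma \ref{restriction}, the same is true on $L^2_0(\X)$. There, $1$ is not an eigenvalue, because $\iota(SL_2(F_v))$ is unbounded. So $\mu$ has norm at most $r$ on $L^2_0(\X)$, which settles this case.

\subsection{Anisotropic groups}

By a theorem of Harder \cite{harder}, the remaining groups are anisotropic of type $A_{d-1}$ with $d\geq3$. In particular, $\X$ is compact. We transfer spectral gap to $v$ from an auxiliary place where the rank is at least two. This strategy is due to Einsiedler, Margulis, Mohammadi and Venkatesh \cite{emmv}, and it is also the one of \cite{mt}. For type $A$ it admits a short treatment that does not depend on the characteristic.

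Choose a place $w\neq v$ at which $\G$ splits. Let $\mathfrak o$ be the valuation ring of $F_w$, let $\varpi$ be a uniformizer, and normalize $|\varpi|=q^{-1}$, where $q$ is the size of the residue field. We give $M_d(F_w)$ the maximum norm and set
\begin{gather*}
H=\G(F_w)=SL_d(F_w),\qquad H_m=\{h\in H\mid\|h-1\|\leq q^{-m}\}\quad(m\geq1),\\
u(t)=1+tE_{1d},\qquad a={\rm diag}(\varpi^{-1},1,\dots,1,\varpi).
\end{gather*}
We need the standard estimate
\begin{equation}\label{decay}
|\langle u(t)f_1,f_2\rangle|\leq Cq^{3m}\max(1,|t|)^{-1/2}\,\|f_1\|\,\|f_2\|
\end{equation}
for $f_1,f_2\in L^2_0(\X)$ fixed by $H_m$, with $C$ independent of $m$. To see it, consider the copy of $SL_2(F_w)$ in the coordinates $1$ and $d$. It normalizes the group $V=\{1+xE_{12}+yE_{d2}\}\cong F_w^2$, which has no invariant vectors in $L^2_0(\X)$. It acts transitively on the non-trivial characters of $V$, with abelian stabilizers. By Mackey's theorem, its representation on $L^2_0(\X)$ is induced from an abelian subgroup, and hence tempered. Now \eqref{decay} follows from \cite[Theorem 2]{chh}, because $|SL_2(\mathfrak o/\varpi^m)|\leq q^{3m}$ and the Harish-Chandra function satisfies $\Xi(g)\leq C\|g\|^{-1/2}$.

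Let $I\subset\G(F_v)$ be an Iwahori subgroup, and put $\deg(g)=[I:I\cap gIg^{-1}]$.

\begin{lem}\label{hecke}
Let $\delta=1/(256d^2)$. For every locally constant $f\in L^2_0(\X)$ there is a constant $C_f$ such that
$$|\langle gf,f\rangle|\leq C_f\deg(g)^{-\delta},\quad\forall g\in\G(F_v).$$
\end{lem}
\begin{proof}
We may assume $\|f\|_\infty\leq1$. Choose $m_0\geq1$ and a compact open subgroup $K=K_v\times K'$ of $\G(\A^w)$ with $K_v\subset I$, such that $H_{m_0}\times K$ fixes $f$. The constants below may depend on these data, but not on $g$.

Let $k_1,\dots,k_M$ represent $(K_v\cap gK_vg^{-1})\backslash K_v$. Then $M\geq\deg(g)/[I:K_v]$. By compactness there is $C_0$ such that $H_m\times K$ has at most $C_0q^{md^2}$ orbits on $\X$ for all $m\geq1$. Let $m$ be the largest integer with $2C_0q^{md^2}<M$, and put $\ell=\lfloor m/128\rfloor$. It suffices to show that $|\langle gf,f\rangle|\leq Cq^{-\ell/2}$, and we may assume that $m$ is large.

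\smallskip
\emph{Good points.} For $b\in H$ define
$$\Phi_b(y)=f(bg^{-1}y)\overline{f(y)},\qquad\text{so that}\qquad\int_\X\Phi_b=\langle b^{-1}gf,f\rangle .$$
This function depends only on the coset $H_{m_0}b$. Let $B$ consist of $1$ and of the elements $u(t)$, where $t$ runs through representatives modulo $\varpi^{m_0}\mathfrak o$ of the elements with $|t|\in\{q^\ell,q^{\ell+1}\}$. Then $|B|\leq Cq^\ell$, and $\Phi_b$ is fixed by $H_{m_0+2\ell+2}$ for each $b\in B$. Fix a finite set $\Omega\subset SL_d(\mathfrak o)$ which maps onto $SL_d(\mathfrak o/\varpi)$. For integers $n\geq m/2$, $c\in\Omega$ and $b\in B$, put
$$A_{n,c,b}(y)=\mathbb E_t\,\Phi_b(u(t)a^ncy)-\int_\X\Phi_b ,$$
where $\mathbb E_t$ is the average over the additive group $\{|t|\leq q^{\lfloor n/4\rfloor}\}$. Averaging over a compact group is an orthogonal projection. So \eqref{decay}, applied to $\Phi_b-\int\Phi_b$, gives $\|A_{n,c,b}\|_2^2\leq Cq^{6\ell-n/8}$. Summing up,
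$$\int_\X\sum_{n,c,b}|A_{n,c,b}|^2\leq C_1q^{7\ell-m/16}\leq C_1q^{-\ell}.$$
Call $y$ \emph{good} if $|A_{n,c,b}(y)|^2\leq2C_1q^{-\ell}$ for all $n,c,b$. The good points have measure at least $1/2$.

\smallskip
\emph{Two nearby good points.} By invariance of the measure, there is $y\in\X$ such that $k_iy$ is good for at least $M/2$ indices $i$. By the choice of $m$, there are two such indices $i\neq j$ for which $y_1=k_iy$ and $y_2=k_jy$ satisfy
$$g^{-1}y_2=rk\,g^{-1}y_1\qquad\text{with }r\in H_m,\ k\in K .$$
The group $\G(\A^w)$ acts freely on $\X$, since $\G(F)$ embeds in $H$. So $r=1$ would give $k_jk_i^{-1}=gkg^{-1}\in K_v\cap gK_vg^{-1}$, which is false. Hence $r\neq1$. As $m$ is large and the center of $H$ is finite, $r$ is not scalar. Since $f$ is $K$-invariant and $H$ commutes with $g$ and $K$,
\begin{equation}\label{compare}
\Phi_1(hy_2)=\Phi_{hrh^{-1}}(hy_1),\quad\forall h\in H .
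\end{equation}

\smallskip
\emph{Expanding the displacement.} Write $r=\lambda+R$, where the scalar $\lambda$ is the $(1,1)$-entry of $r$. Then $|\lambda-1|\leq q^{-m}$ and $\|R\|=q^{-p}$ for an integer $p\geq m$. The reduction of $\varpi^{-p}R$ is non-zero and has vanishing $(1,1)$-entry, so it is not scalar. Hence there is $c\in\Omega$ such that the $(1,d)$-entry of $cRc^{-1}$ has absolute value $q^{-p}$.

Choose $n$ with $2n-p\in\{\ell,\ell+1\}$. Then $n\geq m/2$, and
$$a^ncRc^{-1}a^{-n}=t_0E_{1d}+R',\qquad|t_0|=q^{2n-p},\quad\|R'\|\leq q^{n-p}\leq q^{\ell+1-n}.$$
Let $h=u(t)a^nc$ with $|t|\leq q^{n/4}$. Since $u(t)$ commutes with $E_{1d}$, we get
$$\|hrh^{-1}-u(t_0)\|\leq\max(q^{-m},q^{n/2}\|R'\|)\leq q^{\ell+1-m/4}.$$
For large $m$ it follows that $\|hrh^{-1}u(t_0)^{-1}-1\|\leq q^{2\ell+2-m/4}\leq q^{-m_0}$. Thus $hrh^{-1}\in H_{m_0}b$ for an element $b\in B\setminus\{1\}$ which does not depend on $t$. Averaging \eqref{compare} over $t$ yields
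$$\langle gf,f\rangle+A_{n,c,1}(y_2)=\langle b^{-1}gf,f\rangle+A_{n,c,b}(y_1).$$
Both points are good. Moreover, $|\langle b^{-1}gf,f\rangle|\leq Cq^{-\ell/2}$ by \eqref{decay}, because $f$ and $gf$ are fixed by $H_{m_0}$. Hence $|\langle gf,f\rangle|\leq Cq^{-\ell/2}$, as required.
\end{proof}

We can now finish the proof of Theorem \ref{tau}. Since $\G$ is simply connected, the double cosets of $I$ in $\G(F_v)$ are indexed by the elements $x$ of the affine Weyl group. If $I$ has volume one, then $IxI$ has volume $\deg(x)\geq2^{{\rm length}(x)}$, see \cite{tits}. The affine Weyl group has polynomial growth, so $\deg^{-1}\in L^2(\G(F_v))$.

By Lemma \ref{hecke}, the tensor power $L^2_0(\X)^{\otimes256d^2}$ is spanned by vectors whose diagonal matrix coefficients are square integrable. It is therefore contained in a multiple of the regular representation. As $\G(F_v)$ is not amenable, this tensor power has no almost invariant vectors, and neither does $L^2_0(\X)$.\qed

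\section{Operator algebraic superrigidity and free actions}\label{oas}

In this section and the next, $\Gamma$ is either a group as in Theorem \ref{arithmetic}, or a lattice as in Theorem \ref{lattices} in a group with finite center. So $\Gamma$ is character rigid and has property $\Ttr$. The two deductions in this section follow \cite[Section 3]{pt}.

\subsection{Stabilizers of measure-preserving actions}

The following is the Stuck--Zimmer conjecture for lattices. It was known in the cases covered by \cite{stuckzimmer,bbhp,bbh,dgghl}, and for all lattices in real Lie groups by \cite{my}. The new cases include cocompact lattices in products of rank one groups with a non-archimedean factor.

\begin{thm}
Let $\Gamma$ act ergodically on a standard probability space $(Y,\nu)$ without atoms, preserving the measure. Then almost every stabilizer is contained in the center of $\Gamma$.
\end{thm}
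\begin{proof}
Almost every orbit is infinite. The character $\varphi(g)=\nu(\{y\mid gy=y\})$ is a matrix coefficient of $\sigma=\int^\oplus\ell^2(\Gamma y)\,d\nu(y)$. The representation $\sigma\otimes\bar\sigma$ is an integral of permutation representations on the sets $\Gamma y\times\Gamma y'$. These have no finite orbits, so $\sigma\otimes\bar\sigma$ has no invariant vectors. Hence $\varphi$ is weakly mixing, and Lemma \ref{consequences}(4) applies.
\end{proof}

We do not address the Stuck--Zimmer conjecture for actions of the ambient group.

\subsection{Representations into finite von Neumann algebras}

Let $\lambda$ be the left regular representation and $L\Gamma=\lambda(\Gamma)''$.

\begin{thm}
Suppose that $\Gamma$ has trivial center, and let $\pi\colon\Gamma\to U(N)$ be a tracial representation. Then $\pi(\Gamma)''$ is a direct sum of matrix algebras and at most one copy of $L\Gamma$, in which $\pi$ is given by $\lambda$. In particular, if $\pi(\Gamma)''$ is a {\rm II}$_1$-factor, then $\lambda(g)\mapsto\pi(g)$ extends to an isomorphism $L\Gamma\cong\pi(\Gamma)''$.
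\end{thm}
\begin{proof}
Every extremal character is $\delta_e$ or finite-dimensional, and by Lemma \ref{consequences}(2) there are countably many. So the central decomposition of $\pi(\Gamma)''$ is atomic, with summands as stated.
\end{proof}

\section{Other applications}\label{other}

\subsection{Property $(\tau)$ beyond congruence subgroups}

Lemma \ref{consequences}(1) applies in particular to finite-dimensional representations, and gives the following.

\begin{cor}\label{tfd}
The group $\Gamma$ has property {\rm(T;FD)}. In particular, there is a finite set $Q\subset\Gamma$ such that the Schreier graphs of all subgroups of finite index with respect to $Q$ form a family of expanders.
\end{cor}

Lubotzky and Zimmer \cite{lz} obtained this in the presence of a factor with property (T). Without such a factor, the usual route is through the congruence subgroup property.

Now let $\Gamma$ be an irreducible lattice in a connected, center-free semisimple Lie group without compact factors and of real rank at least two. Dogon and Vigdorovich \cite{dv} showed that if $\Gamma$ has property (T;FD), then character rigidity is equivalent to hyperfinite Hilbert--Schmidt stability and to their robust version of (T;FD). By Theorem \ref{lattices} and Corollary \ref{tfd}, all such lattices have these properties.

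Proposition \ref{main} also gives an explicit gap for each factor separately. It may be compared with the bounds of Kelmer and Sarnak \cite{kelmersarnak} for products of copies of $PSL_2(\R)$.

\begin{cor}
Let $\Lambda\subset G=G_1\times G_2$ be a lattice satisfying the assumptions of Proposition \ref{main}, and let $\mu$ be a symmetric probability measure on $G_2$. If $\mu$ has norm $r$ on $L^2_0(G/\Lambda)$, then it has norm at most $\sqrt r$ on $L^2_0(G/\Lambda')$ for every subgroup $\Lambda'\subset\Lambda$ of finite index.
\end{cor}
\begin{proof}
The representation on $L^2_0(G/\Lambda')$ is the sum of $\rho_0$ and the representation induced from $\ell^2(\Lambda/\Lambda')\ominus\C$.
\end{proof}

\subsection{Limits of finite-dimensional characters}

We close by removing the property (T) assumption from a theorem of Levit, Slutsky and Vigdorovich \cite{lsv}. As in their work, the point is that a uniform spectral gap survives pointwise limits.

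\begin{cor}
Let $(\chi_n)_n$ be a sequence of pairwise distinct finite-dimensional extremal characters on $\Gamma$. Then $\chi_n(g)\to0$ for every non-central $g\in\Gamma$.
\end{cor}
\begin{proof}
By compactness we may assume that $\chi_n$ converges pointwise to a character $\varphi$. By Lemma \ref{consequences}(4), it suffices to show that $\varphi$ is weakly mixing. Let $Q$ be as in Lemma \ref{consequences}(1), and let $\beta$ be the uniform probability measure on $Q\cup Q^{-1}\cup\{e\}$. There is $r<1$ such that $\|\sigma(\beta)\|\leq r$ for every tracial representation $\sigma$ without invariant vectors.

Let $\chi$ be the character of an irreducible representation of finite dimension $d$. For all large $n$ we have $\chi_n\neq\chi$, and so $\int\chi_n\bar\chi\,d\beta^{*2k}\leq r^{2k}$ for all $k$. Hence $\int\varphi\bar\chi\,d\beta^{*2k}\leq r^{2k}$. If the decomposition of $\varphi$ had an atom of mass $t>0$ at $\chi$, then $\varphi\bar\chi-t/d^2$ would be positive definite. These integrals would then be at least $t/d^2$, which is impossible for large $k$.
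\end{proof}

\end{document}
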